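\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\PG}{\mathrm{PG}}
\newcommand{\bL}{\mathbf{L}}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\ord}{ord}

\title{Large planar arcs in odd characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that there is an absolute constant $\varepsilon>0$ such that, for every odd prime power $q$, an arc with more than $(1-\varepsilon)q$ points in the projective plane over $\F_q$ is contained in a conic or in one of the complete arcs of size $q-\sqrt q+1$ constructed by Kestenband.

It follows that, for all large odd squares $q$, the second largest complete arcs have size $q-\sqrt q+1$, as has long been conjectured. It also follows that they are precisely the Kestenband arcs, and that every smaller complete arc has at most $(1-\varepsilon)q$ points.

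A result in a range linear in $q$ was obtained by Voloch for prime $q$. Over a field of characteristic $p$ which is not prime, the theorems of Segre, Voloch, Hirschfeld and Korchm\'aros, and Ball and Lavrauw reach only the arcs within $O(\sqrt{pq})$ points of the maximum size. Our proof starts from the sign in Segre's lemma of tangents, which makes a logarithmic cotangent bundle unstable.
\end{abstract}

\maketitle

\section{Introduction.}

Throughout, $q$ is a power of an odd prime $p$. A {\em planar arc} is a set of points of $\PG(2,q)$ which meets every line in at most two points. It is {\em complete} if it is maximal with respect to inclusion. Planar arcs are the geometric form of linear MDS codes of dimension three, and arcs in higher dimensions project onto them, see \cite{BL2019}.

Segre \cite{Segre1955a} proved that the largest planar arcs are the conics, which have $q+1$ points. Cubic curves contain arcs of about half this size \cite{Zirilli1973}. In between lies a family found by Kestenband \cite{Kestenband1981}. Suppose that $q$ is a square, and let $M_1,M_2$ be Hermitian forms in three variables such that $\det(M_2-\lambda M_1)$ is an irreducible cubic over $\F_{\sqrt q}$. Then the two Hermitian curves meet in an arc of size $q-\sqrt q+1$, which we call a {\em Kestenband arc}.

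The purpose of this article is to show that there are no other large arcs.

\begin{theorem} \label{main}
There is an absolute constant $\varepsilon>0$ with the following property. If $q$ is odd, then every arc of $\PG(2,q)$ with more than $(1-\varepsilon)q$ points is contained in a conic or in a Kestenband arc.
\end{theorem}

There is no restriction on the characteristic or on the subfields of $\F_q$. The arcs on cubic curves show that $\varepsilon\leqslant\frac12$, so the range has the right order of magnitude. We have not computed a value of $\varepsilon$, and we claim no improvement on Voloch's explicit bound for prime $q$.

Segre \cite{Segre1967} showed that the tangents to an arc lie on a curve in the dual plane. Ball and Lavrauw \cite{BL2018} observed that this uses only the square of his lemma of tangents, and obtained new bounds by keeping the sign. We also keep the sign. In our setting it says that the points of the arc give {\em disjoint} rational curves on the double plane branched along Segre's curve.

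There are so many of these curves that the logarithmic cotangent bundle is unstable, and this produces a web of lines (Section~\ref{sec:web}). A descent along the Frobenius map then gives a subfield $\F_r$, with $q=r^k$, and a form which is quadratic in each of $k$ sets of variables (Section~\ref{sec:descent}). The case $k=2$ leads to the Kestenband arcs (Section~\ref{sec:two}). For $k\geqslant3$, the tangents at a point of the arc form a scattered linear set, which carries a form of degree $k+1$ in $k$ variables with no non-trivial zero (Sections~\ref{sec:linear} and~\ref{sec:form}). A Chevalley--Warning count shows that this is impossible.

Several of the tools are borrowed. Studying curves on a surface through subsheaves of its cotangent bundle goes back to Bogomolov \cite{Bogomolov1977}, and we use the instability theorem of Shepherd-Barron \cite{SB1991}. The Wronskian arguments are of the kind developed by St\"ohr and Voloch \cite{SV1986} and Hefez and Voloch \cite{HV1990}. Scattered linear sets come from Blokhuis and Lavrauw \cite{BlL2000}. The final count is an elementary case of the trace formula modulo $p$, see \cite{Fulton1978}.

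\section{The largest complete arcs and the $\sqrt q$ conjecture.}

The known bounds on the size of an arc which is not contained in a conic are as follows.

For $q$ prime, Voloch \cite{Voloch1990} proved the bound $\frac{44}{45}q+\frac89$. For $q$ non-square, he proved the bound $q-\frac14\sqrt{pq}+\frac{29}{16}p-1$ in \cite{Voloch1991}.

For $q$ square, Hirschfeld and Korchm\'aros \cite{HK1996,HK1998} improved Segre's bound to about $q-\frac12\sqrt q$. Ball and Lavrauw \cite{BL2018} then showed that such an arc has fewer than $q-\sqrt q+\sqrt q/p+3$ points. Segre's curve was studied for the Kestenband arcs in \cite{CK1998}, and for second largest complete arcs in general in \cite{GPTU2002}.

The recent progress on the MDS conjecture \cite{CH2026,Fan2026} bounds the size of arcs in higher dimensions. It does not classify planar arcs.

For non-square $q$, Theorem~\ref{main} reads as follows.

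\begin{corollary}
If $q$ is odd and not a square, then every arc of $\PG(2,q)$ with more than $(1-\varepsilon)q$ points is contained in a conic.
\end{corollary}

The $\sqrt q$ conjecture \cite[Conjecture 4]{BL2018} asserts that, for an odd square $q\neq9$, the second largest size of a complete arc is $q-\sqrt q+1$. For large $q$ we obtain this, together with uniqueness and a gap below it.

\begin{corollary}
If $q$ is a sufficiently large odd square, then the complete arcs of $\PG(2,q)$ with more than $(1-\varepsilon)q$ points are exactly the conics and the Kestenband arcs.
\end{corollary}

\begin{proof}
Kestenband arcs are complete \cite{BS1986,FHT1986}, and $q-\sqrt q+1>(1-\varepsilon)q$ for large $q$. A complete arc contained in another arc is equal to it.
\end{proof}

\section{The tangent functions.} \label{sec:tangent}

From now on $A$ is an arc of size $n=q+2-t$, and $t/q$ is smaller than a sufficiently small absolute constant. All constants implied by $O(\cdot)$ are absolute.

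Forms and curves are taken over an algebraic closure $\K$ of $\F_q$, and {\em rational} points are those over $\F_q$. We write $\doteq$ for equality up to a non-zero constant. Symmetric matrices are identified with bilinear forms.

If $s$ is a power of $p$ and $Z$ is a vector, then $Z^s$ is its coordinatewise power. If $P$ is a form in some other variables with coefficients in $\K(Z)$, then $P^{[s]}$ is obtained by raising these coefficients to the power $s$. We call $P$ {\em primitive} if its coefficients are forms in $Z$ with no common factor.

We work in the dual plane, with coordinate vector $Z$. A point $a$ of the original plane gives the line $L_a$ with equation $a\cdot Z=0$. Fix a vector in $\F_q^3$ for each $a\in A$. On $L_a$ we have
$$Z\times Z^q=\varphi_a(Z)\,a,$$
where the binary form $\varphi_a$ has a simple zero at each rational point. Hence
$$F_a=\varphi_a\Big/\prod_{b\in A\setminus\{a\}}(b\cdot Z)$$
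is a form of degree $t$ on $L_a$, whose roots are the tangents to $A$ at $a$. In this notation Segre's lemma of tangents takes the following form.

\begin{lemma} \label{tangents}
If $a,b\in A$ are distinct, then $F_a=-F_b\neq0$ at $L_a\cap L_b$.
\end{lemma}

\begin{proof}
Put $Z=a\times b+\delta$. To first order in $\delta$ we have $Z\times Z^q=(b\cdot\delta)a-(a\cdot\delta)b$. So at $a\times b$ both $F_a$ and $-F_b$ equal the reciprocal of $\prod_{d\neq a,b}(d\cdot Z)$.
\end{proof}

No three of the lines $L_a$ are concurrent. Therefore forms of equal degree on some of these lines, which agree at the points of intersection, are the restrictions of a ternary form. In particular there is a form of degree $2t$ which restricts to $F_a^2$ on every $L_a$. This is Segre's curve. Write it as $GG_2^2$, where $G$ is square-free of degree $2t_0\leqslant 2t$, and put
$$f_a=F_a/G_2,\qquad R=G_2\prod_{a\in A}(a\cdot Z).$$
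Then $f_a$ is a form on $L_a$ with $t_0$ simple rational roots, and
\begin{equation} \label{basic}
\begin{gathered}
G=f_a^2\ \text{ on }L_a,\qquad f_a=-f_b\neq0\ \text{ at }L_a\cap L_b,\\
R\equiv(a\cdot Z)\,\varphi_a/f_a\pmod{(a\cdot Z)^2}.
\end{gathered}
\end{equation}
Thus the curve $R=0$ is smooth at each root of $f_a$.

The signs show that $t_0\neq0$. If $t_0=1$, then $G$ is a non-degenerate conic touching every $L_a$, so $A$ lies on the dual conic. {\em We assume from now on that $t_0\geqslant2$.}

A component $\Gamma$ of $G$ contains at most $2t\deg\Gamma$ singular points of $G$. By \eqref{basic} and B\'ezout's theorem we obtain the following.

\begin{lemma} \label{contact}
Let $A'\subseteq A$ have size $n-O(t)$, and let $\Gamma$ be a component of $G$. Then $\Gamma$ has at least $(n/2-O(t))\deg\Gamma$ points at which $G$ is smooth and some $L_a$, $a\in A'$, has contact of order exactly two. \qed
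\end{lemma}

We will often substitute $Z^s$ for a second vector variable $X$.

\begin{lemma} \label{graph}
Let $s$ be a power of $p$.
\begin{enumerate}
\item[(i)] If $P(Z,X)\neq0$ has degree less than $s$ in $Z$, then $P(Z,Z^s)\neq0$.
\item[(ii)] Let $P_1,P_2$ be coprime forms in $(Z,X)$, of bidegrees $(a_1,b_1)$ and $(a_2,b_2)$, with $P_i(Z,Z^s)\neq0$. Then the greatest common divisor of $P_1(Z,Z^s)$ and $P_2(Z,Z^s)$ has degree at most $a_1b_2+a_2b_1$.
\end{enumerate}
If $P_1,P_2$ have a common factor, but it involves only $Z$, then (ii) holds with $a_1$ added to the bound.
\end{lemma}

\begin{proof}
In (i), distinct monomials remain distinct.

For (ii), let $\ell^s$ denote the image of a line $\ell$ under $Z\mapsto Z^s$. Away from the graph $X=Z^s$, the surfaces $\ell\times\ell^s$ are pairwise disjoint. The set $P_1=P_2=0$ has dimension at most two and does not contain the graph. So for general $\ell$ it meets $\ell\times\ell^s$ in a finite scheme, which has length $a_1b_2+a_2b_1$. The intersection of this scheme with the graph has length equal to the degree of the greatest common divisor.

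For the last assertion, first remove the common factor.
\end{proof}

\section{A web of lines associated with the arc.} \label{sec:web}

We use the following theorem of Shepherd-Barron \cite[Theorem 1]{SB1991}. Let $\mathcal E$ be a bundle of rank two on a smooth projective surface in characteristic $p$, with $c_1^2>4c_2$. Then for some $j\geqslant0$ the $j$-th Frobenius pull-back of $\mathcal E$ has an invertible subsheaf $\mathcal N$ such that $2\mathcal N-p^jc_1$ lies in the positive cone.

Let $\pi:\mathcal X\to\PP^2$ be the canonical resolution of the double plane $w^2=G$. Let $H$ be the pull-back of a line, and let $C_a$ be the strict transform of the curve $w=f_a$ over $L_a$.

\begin{lemma} \label{foliation}
There are a subset $A'\subseteq A$ of size $n-O(t)$ and a rational map $y:\mathcal X\dashrightarrow\PP^2$ such that $y\cdot Z=0$, and $y=a$ on $C_a$ for all $a\in A'$. The map is given by sections of a line bundle whose intersection number with $H$ is $O(t)$.
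\end{lemma}

\begin{proof}
Suppose that the successive centres of the resolution have multiplicity $2b_i$ or $2b_i+1$ on the branch curve, and let $\mathsf E_i$ be the pull-backs of the exceptional curves. The usual formulae, which hold for odd $p$ (see \cite[Section 2]{Gu2016}), are
\begin{gather*}
K_{\mathcal X}=(t_0-3)H-\sum(b_i-1)\mathsf E_i,\qquad K_{\mathcal X}^2=2(t_0-3)^2-2\sum(b_i-1)^2,\\
\chi(\mathcal O_{\mathcal X})=2+\tfrac12t_0(t_0-3)-\tfrac12\sum b_i(b_i-1).
\end{gather*}
By Noether's formula,
$$K_{\mathcal X}^2-4c_2(\mathcal X)=5K_{\mathcal X}^2-48\chi(\mathcal O_{\mathcal X})\geqslant-14t_0^2.$$

By \eqref{basic}, the $C_a$ are disjoint smooth rational curves. Moreover $G$ has at most double points on $L_a$, so $b_i=1$ for all centres over $L_a$. Hence $K_{\mathcal X}\cdot C_a=t_0-3$ and $C_a^2=1-t_0$.

Let $C=\sum C_a$ and $\mathcal E=\Omega^1_{\mathcal X}(\log C)$. Its Chern classes are $c_1=K_{\mathcal X}+C$ and $c_2=c_2(\mathcal X)-2n$, so
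$$\gamma:=c_1^2-4c_2\geqslant n(t_0+3)-14t_0^2.$$

The Jacobian divisor $\mathcal R$ of $\pi$ satisfies $\mathcal R\cdot H=2t_0$. For any invertible subsheaf $\mathcal M$ of $\Omega^1_{\mathcal X}$ we have
\begin{equation} \label{sub}
\mathcal M(-\mathcal R)\subset\pi^*\Omega^1_{\PP^2}\subset\mathcal O(-H)^{\oplus3},\qquad\text{so}\qquad \mathcal M\cdot H\leqslant2t_0.
\end{equation}

By Shepherd-Barron's theorem there is a least $j$ for which the $j$-th Frobenius pull-back of $\mathcal E$ has a saturated invertible subsheaf $\mathcal N$ such that $\Delta=2\mathcal N-p^jc_1$ satisfies $\Delta\cdot H>0$. The Whitney formula gives $\Delta^2\geqslant p^{2j}\gamma$.

Suppose that $j>0$. By minimality and Cartier descent, $\mathcal N$ is not preserved by the canonical connection. Its second fundamental form then embeds $\mathcal O(\Delta)$ in $\Omega^1_{\mathcal X}$, so $\Delta\cdot H\leqslant 2t_0$. But the Hodge index theorem gives $(\Delta\cdot H)^2\geqslant2\gamma>4t_0^2$. Therefore $j=0$.

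On $C_a$, the bundle $\mathcal E$ is an extension of $\mathcal O$ by $\mathcal O(-2)$. Thus $\mathcal N\cdot C_a\leqslant0$ and $\Delta\cdot C_a\leqslant2$. Let $\nu\leqslant 2$ be the mean of the numbers $\Delta\cdot C_a$, and put
$$H'=H+\frac{C}{t_0-1},\qquad \Delta'=\Delta+\sum_a\frac{\Delta\cdot C_a}{t_0-1}\,C_a.$$
The class $H'$ is nef and orthogonal to every $C_a$, and
$$H'^2>\frac n{t_0-1},\qquad \Delta'^2\geqslant\gamma+\frac{n\nu^2}{t_0-1},\qquad \Delta'\cdot H'=\Delta\cdot H'=\Delta\cdot H+\frac{n\nu}{t_0-1}.$$
Since $\Delta$ lies in the positive cone, $\Delta\cdot H'>0$, and the Hodge index theorem gives
$$\Delta\cdot H\geqslant\frac n{t_0-1}\Big(\sqrt{(t_0-1)\gamma/n+\nu^2}-\nu\Big).$$
The right side decreases with $\nu$. At $\nu=2$ the radicand is at least $(t_0+1)^2-14t_0^2(t_0-1)/n$. It follows that $\Delta\cdot H\geqslant n-14t_0$, and so $\mathcal N\cdot H\geqslant n-6t_0-3$.

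Let $A'$ be the set of $a$ for which $\mathcal N$ has a non-zero residue along $C_a$. Then $\mathcal M=\mathcal N(-\sum_{a\in A'}C_a)$ is contained in $\Omega^1_{\mathcal X}$, and $\mathcal M\cdot H\geqslant-6t_0-3$. By \eqref{sub}, $|A'|\geqslant n-8t_0-3$.

The embedding in \eqref{sub} writes a generator of $\mathcal M$ as $y\cdot dZ$, where $y\cdot Z=0$ and $y$ is a triple of sections of $\mathcal R-\mathcal M-H$. For $a\in A'$ this differential is generically conormal to $C_a$, so $y=a$ on $C_a$.
\end{proof}

\begin{theorem} \label{web}
There are a power $r>1$ of $p$, a form $S$, and a primitive symmetric $3\times3$ matrix $e$ of forms in $Z$, with the following properties. The entries of $e$ are not all $p$-th powers, $\det e\neq0$, and $E=e^{[r]}$ has degree $O(t)$. Moreover
$$-(\adj E)(Z,Z)=GS^2,$$
and for $a\in A'$ and $Z\in L_a$,
\begin{equation} \label{leaf}
E(a,a)=0,\qquad E(a,\cdot)\times Z=Sf_a\,a.
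\end{equation}
\end{theorem}

\begin{proof}
Let $\bar y$ be the conjugate of $y$ over $\K(Z)$. Suppose that $\bar y=y$. Then $y$ is a primitive vector of forms of degree $O(t)$, and it vanishes at $L_a\cap L_b$ for all distinct $a,b\in A'$. So it vanishes on $L_a$, which is absurd. Hence $\bar y\neq y$.

Take general affine coordinates $(x_1,x_2)$, and a direction $v=(v_1,v_2,0)$. After removing its content, the norm of $y\cdot v$ is an irreducible polynomial
$$P=P_{11}v_1^2+2P_{12}v_1v_2+P_{22}v_2^2$$
of degree $O(t)$ in $x_1,x_2$.

For $a\in A'$, both $P$ and $P'=(v_1\partial_1+v_2\partial_2)P$ vanish along $L_a$ when $v$ is the direction of $L_a$. Their resultant in $v$ has degree $O(t)<|A'|$, so it is zero. Hence $P$ divides $P'$. Since $P'$ has smaller degree in $x_1,x_2$, we get $P'=0$. That is,
$$\partial_1P_{11}=\partial_2P_{22}=0,\qquad\partial_2P_{11}=-2\partial_1P_{12},\qquad\partial_1P_{22}=-2\partial_2P_{12}.$$

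These equations show that $\partial_2^2P_{11}=\partial_1^2P_{22}$, and that this polynomial lies in $\K[x_1^p,x_2^p]$. Subtract from $P$ multiples, over this ring, of $(x_1v_2-x_2v_1)^2$ and then of $v_i(x_1v_2-x_2v_1)$. This brings all three coefficients into $\K[x_1^p,x_2^p]$. So $P$ is a quadratic form in $Z\times v$ whose coefficients are $p$-th powers.

Homogenising and removing common factors gives a primitive matrix $E$ of $p$-th powers, of degree $O(t)$, with $E(y,y)=0$. We have $E(y,\cdot)\times Z=\lambda y$, where $\lambda^2=-(\adj E)(Z,Z)$ is the discriminant of $E$ on the line $Z$. This discriminant defines the function field of $\mathcal X$. Hence $\lambda=Sw$ for some form $S$, and restriction to $C_a$ gives \eqref{leaf}. As $t_0\geqslant2$, the matrix $E$ is not constant. Write $E=e^{[r]}$ with $r$ maximal.

Suppose that $\det e=0$. Then $-\adj e=\kappa\,bb^T$ for a form $\kappa$ and a vector $b$ of forms, and $GS^2=\kappa^r(b^r\cdot Z)^2$. So a component $\Gamma$ of $G$ divides $\kappa$, and $e$ has rank one on $\Gamma$. On the normalisation of $\Gamma$ write $e=\kappa'\ell\ell^T$, where $\ell$ is a morphism to $\PP^2$.

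At each point in Lemma~\ref{contact} where $\kappa'\neq0$, the tangent $L_a$ contains $\ell^r$, by \eqref{leaf}. Let primes on $Z$ denote derivatives in a local parameter. Then $\det(\ell^r,Z,Z')$ is a section of degree $O(t)\deg\Gamma$ with at least $(n/2-O(t))\deg\Gamma$ zeros, so it is zero. Differentiating gives $\det(\ell^r,Z,Z'')=0$. Since $\ell^r$ has derivative zero, it is not proportional to $Z$. Hence $\det(Z,Z',Z'')=0$ identically, which contradicts the existence of a tangent with contact two.
\end{proof}

\section{A multi-quadratic form for the arc.} \label{sec:descent}

Put
\begin{gather*}
h=\det e,\qquad c=-\adj e,\qquad m=\deg c,\qquad s=q/r,\\
Q=E(Z\times Z^q,Z\times Z^q),\qquad B=c^{[r]}(Z,Z^q).
\end{gather*}
Since $rm=O(t)$, the ratio $m/s$ is small. Remove from $A'$ the $O(t)$ points $a$ for which $L_a$ is a component of $Sh$.

\begin{lemma} \label{identities}
There is a form $\Theta$ such that $c(Z^s,Z^s)=G\Theta^2$. For $a\in A'$, we have $(f_a\Theta)^r=Sf_a$ at the rational vectors of $L_a$. With $D=G^{(r+1)/2}S\Theta^r$,
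\begin{equation} \label{key}
S(B-D)=h^rR,\qquad SQ=-R(B+D).
\end{equation}
\end{lemma}

\begin{proof}
For $a\in A'$ put $g_a=Sf_a$, and define $\tilde g_a$ on $L_a$ by $E(a,\cdot)\times Z^q=\tilde g_a\,a$. The form $\tilde g_a$ is an $r$-th power, and it agrees with $g_a$ at rational vectors. So it is non-zero, and its $r$-th root is divisible by $f_a$. By \eqref{basic}, the quotients agree at the intersections of the lines, so they are the restrictions of a form $\Theta$.

On $L_a$ we have $c^{[r]}(Z^q,Z^q)=\tilde g_a^2$. Hence $c(Z^s,Z^s)-G\Theta^2$ vanishes on $L_a$. Its degree is $m+2s\leqslant\frac23q+O(t)<|A'|$, so it is zero.

Now $D^2=c^{[r]}(Z,Z)\,c^{[r]}(Z^q,Z^q)$ and $\adj c^{[r]}=h^rE$. Therefore
$$D^2-B^2=h^rQ.$$
On $L_a$ we have $B=D=g_a\tilde g_a$. Since the entries of $E$ have zero derivatives,
$$Q\equiv-2\varphi_a\tilde g_a\,(a\cdot Z)\pmod{(a\cdot Z)^2}.$$
Comparing with \eqref{basic}, we see that $S(B-D)-h^rR$ is divisible by $(a\cdot Z)^2$ for every $a\in A'$. Its degree is $q+O(t)<2|A'|$, so it is zero. The second identity follows.
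\end{proof}

\begin{lemma} \label{sizes}
The integer $r$ exceeds any given absolute constant, provided $t/q$ is small enough. Moreover $\deg\Theta=O(m)$ and $t_0\geqslant s/2$. The form $h$ is coprime to $G\Theta$ and divisible by $S$, and $c$ is primitive.
\end{lemma}

\begin{proof}
The primitive part of $c(X,X)$ is irreducible, because $h\neq0$. It is not a matrix of $p$-th powers, because $e$ is proportional to its adjugate. So for some partial derivative $\partial$, the forms $c(X,X)$ and $(\partial c)(X,X)$ have no common factor involving $X$. After putting $X=Z^s$, both are divisible by $\Theta$. Lemma~\ref{graph} gives $\deg\Theta=O(m)$.

Comparing degrees, $s=t_0+O(m)$. Hence $t_0\geqslant s/2$ and $q=rs\leqslant rt+O(t)$, so $r$ is large.

We claim that $\ord_\Gamma Q\leqslant2$ for every irreducible curve $\Gamma$. Indeed, $Q$ is a quadratic form in $Z$ whose coefficients are $r$-th powers. If $\ord_\Gamma Q\geqslant3$, then these coefficients vanish on $\Gamma$. This says that, on $\Gamma$, the conic $e(y,y)$ is divisible by $y\cdot Z^s$. The other factor is a non-zero section of negative degree $(\deg e-s)\deg\Gamma$, which is impossible.

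Let $\Gamma$ divide $G\Theta$, and put $j=\ord_\Gamma S$. Then $\ord_\Gamma D>j+2$, whereas $\ord_\Gamma(B+D)\leqslant j+2$ by \eqref{key}. So $B$ and $B-D$ have the same order, and it is at most $j+2$. On the other hand $2B=Z^q\cdot\nabla(GS^2)$ has order at least $2j-1$. Thus $j\leqslant3$, and \eqref{key} gives $r\ord_\Gamma h\leqslant8$. Hence $\Gamma$ does not divide $h$.

A common factor of the entries of $c$ would divide both $h$ and $G\Theta^2$, so $c$ is primitive. Finally, $GS^2$ has gradient $2c^{[r]}Z$ and Hessian matrix $2c^{[r]}$. So every component of $S$ divides $h$, and $S$ is square-free.
\end{proof}

\begin{theorem} \label{tensor}
We have $q=r^k$ for some $k\geqslant2$, and $S$ is constant. There is an irreducible form $T(Z_0,\ldots,Z_{k-1})$, quadratic in each of $k$ vector variables, such that
\begin{align}
T^{[r]}(Z_1,\ldots,Z_{k-1},Z_0)&=T(Z_0,\ldots,Z_{k-1}), \label{cyclic}\\
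T(Z,Z^r,\ldots,Z^{r^{k-2}},X)&=\Lambda(Z)\,c(X,X), \label{special}
\end{align}
where $\Lambda$ is a form satisfying $\Theta^2=S^2\Lambda^{r-1}$.
\end{theorem}

\begin{proof}
Put $s_j=q/r^j$. We construct irreducible primitive forms $T_j(X_1,\ldots,X_j)$, quadratic in each $X_i$, with coefficients of degree $m_j$ in $Z$, such that
\begin{equation} \label{shift}
T_j^{[r]}(X_1,\ldots,X_{j-1},Z)=\rho_j\,T_j(Z^{s_j},X_1,\ldots,X_{j-1}).
\end{equation}
Here $\rho_j$ is to be a quotient of forms in $Z$ of degree $O(m_j)$, uniformly in $j$. By Lemma~\ref{sizes} we can start with $T_1=c(X_1,X_1)$ and $\rho_1=S^2/\Theta^2$.

Suppose that $T_j$ has been constructed and that $m_j>0$. Comparing degrees in \eqref{shift} gives $(r-O(1))m_j\leqslant2s_j$. So $m_j/s_j$ is small and $s_j>r/3$. Both $r$ and $s_j$ are powers of $p$, so $r$ divides $s_j$. Define
$$T'(X_1,\ldots,X_{j+1})=\tfrac12(X_{j+1}\cdot\nabla_Z)^2\big(\rho_jT_j(X_1,\ldots,X_j)\big).$$
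The degree of $\rho_jT_j$ in $Z$ is $2$ modulo $p$. Euler's identity and \eqref{shift} therefore give
\begin{equation} \label{twoends}
T'(X_1,\ldots,X_j,Z)=\rho_jT_j,\qquad T'(Z^{s_j},X_1,\ldots,X_j)=T_j^{[r]},
\end{equation}
where the right sides are evaluated at $(X_1,\ldots,X_j)$.

We claim that the coefficients of $T'$ are $r$-th powers. Suppose that they are $p^i$-th powers, where $p^i<r$. Their $p^i$-th roots can be written with a common denominator, with all degrees $O(m_j)/p^i$. Take $p^i$-th roots of the coefficients in the second equation of \eqref{twoends}, and differentiate. The right side gives zero, and so does $Z^{s_j/p^i}$. By Lemma~\ref{graph}(i), all the derivatives of the roots vanish. So the coefficients are $p^{i+1}$-th powers, and the claim follows by induction.

Let $T_{j+1}$ be the primitive form for which $T_{j+1}^{[r]}$ is proportional to $T'$. By \eqref{twoends} there are non-zero forms $\Xi,\Xi'$ in $Z$ such that
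\begin{equation} \label{xi}
T_{j+1}^{[r]}(X_1,\ldots,X_j,Z)=\Xi\,T_j,\qquad T_{j+1}(Z^{s_{j+1}},X_1,\ldots,X_j)=\Xi'\,T_j.
\end{equation}

Suppose that $T_{j+1}$ is a product of two non-constant factors. Since $T_j$ is irreducible, \eqref{xi} shows that one factor involves no $X_i$ other than $X_{j+1}$, and that one involves no $X_i$ other than $X_1$. Neither factor is free of all the $X_i$. Hence $j=1$, and $c$ is proportional to a matrix of $r$-th powers, a contradiction.

So $T_{j+1}$ is irreducible. Giving two general sets of constant values to $X_1,\ldots,X_j$, we obtain coprime forms in $X_{j+1}$ and $Z$. Lemma~\ref{graph}(ii) then gives $\deg\Xi\leqslant4m_{j+1}$. In the same way $\deg\Xi'\leqslant4m_{j+1}$. Thus \eqref{shift} holds for $j+1$, with $\rho_{j+1}=\Xi/\Xi'$.

Since $s_j$ decreases, we reach some $k\geqslant2$ with $m_k=0$. The last $\Xi$ and $\Xi'$ are constants, so \eqref{xi} gives $2=m_{k-1}=2s_k$. Hence $q=r^k$. A suitable constant multiple $T$ of $T_k$ satisfies \eqref{cyclic}, and iterating the second equation of \eqref{xi} gives \eqref{special}.

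By \eqref{cyclic} and \eqref{special},
\begin{equation} \label{first}
T(X,Z^r,\ldots,Z^{r^{k-1}})=\Lambda^r\,c^{[r]}(X,X).
\end{equation}
So $T(Z,Z^r,\ldots,Z^{r^{k-1}})$ equals both $\Lambda G\Theta^2$ and $\Lambda^rGS^2$. This gives $\Theta^2=S^2\Lambda^{r-1}$. Now $S$ divides both $\Theta$ and $h$, which are coprime, so $S$ is constant.
\end{proof}

After rescaling $e$, we assume that $S=1$.

\section{Kestenband arcs.} \label{sec:two}

\begin{lemma} \label{ktwo}
If $k=2$, then $A$ is contained in a Kestenband arc.
\end{lemma}

\begin{proof}
By \eqref{special}, the matrix $e$ has degree one. So $E(y,y)=Z^r\cdot\Psi(y)$, where $\Psi$ is a vector of three quadratic forms. They have no common factor, because $e$ is primitive and non-degenerate. By \eqref{key}, $R$ divides $Q$. Hence $E(a,a)=0$ on $L_a$ for every $a\in A$, which means that
$$\Psi(a)\times a^r=0.$$
Since $a^{r^2}=a$, the quintics $y\times\Psi^{[r]}(\Psi(y))$ vanish on $A$.

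Suppose that these quintics are not all zero. Then some irreducible curve $\Gamma$ of degree at most five contains at least $n/5>5(r+2)$ points of $A$. By B\'ezout's theorem, $\Psi(y)$ and $y^r$ define the same map on $\Gamma$. This is impossible, as they have degrees at most $2\deg\Gamma$ and exactly $r\deg\Gamma$.

Therefore $\Psi$ is a quadratic Cremona transformation, with inverse $\Psi^{[r]}$. The bilinear forms $M$ with $M(y,\Psi(y))=0$ form a space of dimension two, and this space is stable under $M\mapsto(M^{[r]})^T$. By Lang's theorem it has a basis $M_1,M_2$ of Hermitian forms over $\F_q$. Both Hermitian curves contain every $a\in A$ with $\Psi(a)\neq0$, and so all but at most three points of $A$.

A degenerate Hermitian curve is covered by $r+1$ lines, so it contains at most $2r+2$ points of $A$. Hence $\det(M_2-\lambda M_1)$ is an irreducible cubic over $\F_r$, and so also over $\F_q$. Finally $\Psi(y)\doteq M_1(y,\cdot)\times M_2(y,\cdot)$. A rational zero of $\Psi$ would give a root of this cubic in $\F_q$. So $A$ lies on both curves.
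\end{proof}

\section{The tangents form a scattered linear set.} \label{sec:linear}

In this section and the next we assume that $k\geqslant3$.

A {\em multiform} is a polynomial which is homogeneous in each of $Z_0,\ldots,Z_{k-1}$. It is {\em bounded} if each of these degrees is $O(1)$. Define
$$\widehat P=P(Z,Z^r,\ldots,Z^{r^{k-1}}),\qquad \sigma P=P^{[r]}(Z_1,\ldots,Z_{k-1},Z_0).$$
Thus $\sigma T=T$. Indices are read modulo $k$. For $a\in A$ put $a_i=a^{r^i}$ and
$$\bL_a=L_{a_0}\times\cdots\times L_{a_{k-1}}.$$
Since $r$ is large, a bounded multiform $P$ is zero if and only if $\widehat P$ is. Likewise $P$ vanishes on $\bL_a$ if and only if $\widehat P$ vanishes on $L_a$. Also $\deg\widehat P=O(s)=O(t)$. Hence:
\begin{equation} \label{vanish}
\text{a bounded multiform vanishing on $\bL_a$ for all $a\in A'$ is zero.}
\end{equation}

Let $c_i$ be the matrix of $T$ as a quadratic form in $Z_i$, and let $N_i=\adj c_i$. By \eqref{first},
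$$\widehat c_0=\Lambda^rc^{[r]},\qquad\widehat N_0=\Lambda^{2r}h^rE.$$
Remove from $A'$ the $O(t)$ points $a$ for which $L_a$ is a component of $\Lambda$.

Let $a\in A'$. By \eqref{leaf} and the symmetry $\sigma$, every $N_i(a_i,a_i)$ vanishes on $\bL_a$, while $T$ and the $\det c_i$ do not. So in each variable, the restriction of $T$ to $\bL_a$ is the square of a linear form times a function of the other variables. By unique factorisation it equals $f^2$, where $f$ is multilinear. On $L_a$ we have
\begin{equation} \label{fhat}
\widehat f\,^2=f_a^2\Lambda^r.
\end{equation}

The form $f$ is irreducible. Otherwise the sets of variables occurring in its factors, being permuted by $\sigma$, would be the cosets of a proper subgroup of $\mathbb Z/k\mathbb Z$. Then $\widehat f$ would be a constant times a power of $\widehat f_1$, where the factor $f_1$ does not involve $Z_{k-1}$. So $\widehat f$ would have at most $2r^{k-2}<t_0$ distinct roots, contradicting \eqref{fhat}.

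Choose rational coordinates $Z=(z,\eta)$, with $z\in\K^2$ and $\eta=a\cdot Z$, and use the conjugate coordinates $(z_i,\eta_i)$ for $Z_i$. Write
$$T=f^2+\sum_j\mu_j(z_0,\ldots,z_{k-1})\,\eta_j+\cdots,$$
and let $V\subset\bL_a$ be the hypersurface $f=0$.

For a binary linear form $l=(l',l'')$, let $l^\perp=(-l'',l')$ be its zero. Let $l_i$ denote $f$ regarded as a linear form in $z_i$. Expanding the determinants, we find that on $\bL_a$
\begin{equation} \label{minors}
\det c_i\doteq\big(\mu_i|_{z_i=l_i^\perp}\big)^2,\qquad
\frac{\partial N_i(a_i,a_i)}{\partial\eta_j}\doteq\mu_j|_{z_i=l_i^\perp}\quad(j\neq i).
\end{equation}
By the first formula, no $\mu_j$ vanishes on $V$. So the expressions in the second formula are non-zero.

The next lemma says that $\bL_a$ moves in a $k$-dimensional family of products of lines on which $T$ is a square.

\begin{lemma} \label{family}
Each $\det c_i$ is the square of a multiform $h_i$.

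For $a\in A'$ there are linear forms $\xi_i(v;z_i)$ in $z_i$, whose coefficients are power series without constant term in $v\in\K^k$, such that
\begin{equation} \label{square}
T|_{\eta_i=\xi_i(v;z_i)}=w(v,z)^2,\qquad w(0,z)=f.
\end{equation}
Here $w$ is multilinear in the $z_i$, with coefficients in $\K[[v]]$. If $\zeta_i$ is the part of $\xi_i$ linear in $v$, then the matrix $M(z)$ of the map $v\mapsto(\zeta_i(v;z_i))_i$ has non-zero determinant.
\end{lemma}

\begin{proof}
On the line $y\cdot Z_i=0$, the quadratic form $N_i(y,y)$ has discriminant $-T\det c_i$. This is not a square, since $T$ is irreducible and involves $Z_i$. Let $y_0$ be a root for $i=0$, and let $\mathbb E$ be the quadratic extension which it generates.

Consider a polynomial of bounded degree in the $Z_i$ and $y_0$ which, for every $a\in A'$, vanishes on $\bL_a$ when $y_0=a$. Its resultant with $N_0$ on the line $y\cdot Z_0=0$ is zero by \eqref{vanish}. So the polynomial is zero in $\mathbb E$.

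For $j\neq0$, let $y_j$ be the gradient of $N_0(y_0,y_0)$ with respect to $Z_j$, with $y_0$ held fixed. Then $y_j\cdot Z_j=0$. On $\bL_a$, with $y_0=a$, the vector $y_j$ is a non-zero multiple of $a_j$, by \eqref{minors}. The previous paragraph therefore gives the following identity in $\mathbb E$, for all $i\neq j$ and all constant vectors $X$:
\begin{equation} \label{flat}
N_i(y_i,y_i)=0\quad\text{when the argument $Z_j$ of $N_i$ is replaced by $y_j\times X$.}
\end{equation}

In particular $y_i$ is a root of $N_i$ on $y\cdot Z_i=0$, and it lies in $\mathbb E$. So all the $\det c_i$ are equal modulo squares. Since $\det c_i$ does not involve $Z_i$, their common square-free part is constant. This proves the first assertion.

Now work in the formal neighbourhood of a general point $z^0$ of $\bL_a$. There $y_i$ is the unique root of $N_i$ on $y\cdot Z_i=0$ which is close to $a_i$. Let $Z_j$ move along the line $L_{y_j}$, keeping the other variables fixed. By \eqref{flat}, each $y_i$ continues to satisfy its defining equations, so it does not change. Doing this for each $j$ in turn, we see that $N_i(y_i,y_i)$ vanishes on the product of the lines $L_{y_j}$.

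Apply this to the point $z=z^0$, $\eta=v$, and write $L_{y_i}$ as $\eta_i=\xi_i(v;z_i)$. As before, $T$ is the square of a multilinear form on the product of these lines. The square root has coefficients in $\K[[v]]$, because $f(z^0)\neq0$ and $p$ is odd. Finally $M(z^0)$ is the identity matrix.
\end{proof}

Fix $a\in A'$, and let $U=\K^k$ be the space of vectors $v$. The terms of \eqref{square} which are linear in $v$ give
\begin{equation} \label{linear}
\mu^TM(z)v=2f\,w_1(v,z),
\end{equation}
where $w_1$ is the linear part of $w$. So the multilinear form $\det M$ vanishes on $V$, and $\det M\doteq f$.

Conversely, suppose that linear forms $b_j(z_j)$ satisfy $\sum\mu_jb_j=0$ on $V$. Then $(\adj M)b$ vanishes on $V$, so $M^{-1}b$ is a constant vector. Thus $v\mapsto(\zeta_j(v))_j$ identifies $U$ with the space of all such relations.

This space is stable under $\sigma$. Its fixed vectors form a $k$-dimensional $\F_r$-space $U_0$ which spans $U$. For non-zero $v\in U_0$, the linear form $\zeta_0(v)$ is non-zero and rational, and $\zeta_i(v)=\zeta_0(v)^{[r^i]}$. From now on we use coordinates on $U$ given by a basis of $U_0$. Then $\sigma$ acts on forms in $v$ by raising coefficients to the power $r$.

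The specialisation of $\det M$ is now a Moore determinant, so
\begin{equation} \label{moore}
\widehat f\doteq\prod_{\langle v\rangle\in\PP(U_0)}\zeta_0(v;z).
\end{equation}
Hence all roots of $\widehat f$ are rational, and each has multiplicity of the form $1+r+\cdots+r^{\omega-1}$.

\begin{lemma} \label{scattered}
The forms $\Lambda$ and $\Theta$ are constant. Hence $\widehat f\doteq f_a$ has simple roots.
\end{lemma}

\begin{proof}
Let $\Gamma$ be a component of $\Lambda$. It divides $\Theta$, so it does not divide $h$. Also $\deg\Gamma\leqslant\deg\Lambda=O(t)$.

Suppose first that $\Gamma$ divides $G$, and let $j=\ord_\Gamma\Lambda$. Choose a point in Lemma~\ref{contact} which lies on no other component of $\Lambda$. By \eqref{fhat}, $\widehat f$ has multiplicity $1+rj$ there. So \eqref{moore} gives $j\equiv1\pmod r$.

By \eqref{special}, $\widehat h_{k-1}^{\,2}\doteq\Lambda^3h^2$. Hence $\widehat h_{k-1}$ has order $3j/2$ along $\Gamma$, which is $(r+3)/2$ modulo $r$. But $\widehat h_{k-1}$ is a cubic form in $Z$ whose coefficients are $r$-th powers. After removing the greatest common power of $\Gamma$ from these coefficients, it has order at most $3$. So its order is $0,1,2$ or $3$ modulo $r$, a contradiction.

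Suppose now that $\Gamma$ does not divide $G$. For $a\in A'$, a point of $\Gamma\cap L_a$ is a root of $\widehat f$, so it is rational. By Lemma~\ref{identities} it is a root of $f_a$. Since $R$ is smooth at such a point, $\Gamma$ does not divide $R$. Moreover, the zeros of $R$ on $\Gamma$ lie on $G$ or on the factor $R/\prod_{a\in A'}(a\cdot Z)$, which has degree $O(t)$. By \eqref{key}, $Q=-h^rR^2$ on $\Gamma$. So $Q$ has only $O(t)\deg\Gamma$ distinct zeros on $\Gamma$.

Let $\widetilde\Gamma$ be the normalisation of a component of the inverse image of $\Gamma$ in the double plane. On it, the two roots $y,\bar y$ of $E$ on the line $Z$ are distinct maps of degree $O(t)\deg\Gamma$, and $Z$ is proportional to $y\times\bar y$. So one of them, say $y$, has non-zero derivative. It lies on the non-degenerate conic $E$, whose coefficients have derivative zero. Hence $\det(y,y',y'')$ is a non-zero section. Its degree is $O(t)\deg\Gamma$, since $\widetilde\Gamma$ has genus $O(t)\deg\Gamma$.

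The section $y\cdot Z^q$ has degree at least $q\deg\Gamma$, and each of its zeros is a zero of $Q$. At a zero of order $j\geqslant3$, the sections $y'\cdot Z^q$ and $y''\cdot Z^q$ vanish to order at least $j-2$, and therefore so does $\det(y,y',y'')$. Summing over the zeros gives $q\deg\Gamma=O(t)\deg\Gamma$, a contradiction.
\end{proof}

In other words, the tangents at $a$ form a scattered $\F_r$-linear set of rank $k$.

\section{A form with no zeros.} \label{sec:form}

We keep $a\in A'$ fixed. For $v\in U$ put $z_i(v)=\zeta_i(v)^\perp$. Then $M(z(v))v=0$, so
$$\adj M(z(v))=v\,\lambda(v)^T,$$
where $\lambda_0,\ldots,\lambda_{k-1}$ are forms of degree $k-2$ over $\F_q$ and $\sigma\lambda_j=\pm\lambda_{j+1}$. Expanding $\det M$ along row $i$ gives
\begin{equation} \label{li}
l_i(z(v))\doteq\lambda_i(v)\,\zeta_i(v).
\end{equation}

The map $v\mapsto z(v)$ from $\PP(U)$ to $V$ is birational, with inverse $z\mapsto\ker M(z)$. It is a local isomorphism wherever all the $\lambda_i(v)\zeta_i(v)$ are non-zero. At such a point, $V$ projects locally isomorphically onto any $k-1$ factors of $\bL_a$.

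By \eqref{linear}, there is a non-zero rational function $\Pi$ such that
$$\mu(z(v))=\Pi(v)\,\lambda(v).$$
Differentiating \eqref{linear} with respect to $z_0$ at $z=z(v)$, and using \eqref{li}, we get $w_1(v,z(v))\doteq\Pi(v)$. Let $\xi_j^{(2)}$ be the quadratic part of $\xi_j$. At $z=z(v)$, the terms of \eqref{square} which are quadratic in $v$ read $\sum\mu_j\xi_j^{(2)}=w_1^2$. Hence
\begin{equation} \label{pi}
\Pi\doteq\sum_j\lambda_j(v)\,\xi_j^{(2)}(v;z_j(v)).
\end{equation}
So $\Pi$ is a form of degree $k+1$. Since $\sigma\Pi=\pm\Pi$, a constant multiple of it is defined over $\F_r$, and we replace $\Pi$ by this multiple.

From \eqref{minors} and \eqref{li} we obtain, at $z(v)$,
\begin{equation} \label{pullback}
h_i\doteq\lambda_i^2\Pi,\qquad\frac{\partial N_0(a,a)}{\partial\eta_1}\doteq\lambda_0^2\lambda_1\Pi.
\end{equation}

\begin{lemma} \label{nozero}
None of the forms $\lambda_j$ and $\Pi$ vanishes at a non-zero vector of $U_0$.
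\end{lemma}

\begin{proof}
Let $v\in U_0$ be non-zero, and let $P$ be the root of $\zeta_0(v)$ on $L_a$. It is a simple root of $\widehat f$, so $\lambda_0(v)\neq0$ by \eqref{li}. The other $\lambda_j(v)$ are its conjugates, up to sign. Now $\mu_0(z(v))\doteq(\partial G/\partial\eta)(P)$. So it suffices to show that $G$ is smooth at $P$.

Take rational affine coordinates $Z=(x,\eta,1)$, with $P$ at the origin and $a=(0,1,0)$. By \eqref{leaf}, $E_{22}=\eta^rJ$ for some $r$-th power $J$. Since $\widehat N_0\doteq h^rE$ and $\widehat h_0\doteq h^r$, the restriction of $J$ to $L_a$ is, up to a constant, the specialisation of
$$\frac1{h_0}\,\frac{\partial N_0(a,a)}{\partial\eta_1}.$$
By \eqref{pullback} this function of $z_1,\ldots,z_{k-1}$ pulls back to a non-zero constant times $\lambda_1$, under a map which is a local isomorphism at $v$. Hence $J(P)\neq0$.

On $L_a$ we have $f_a=E_{23}x-E_{12}$. So $E_{12}(P)=0$ and $E_{23}(P)\neq0$, and $h(P)^r=-E_{11}(P)E_{23}(P)^2$.

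Suppose that $G$ is singular at $P$. Then $h(P)=0$, so $E_{11}(P)=0$, and $c(P)$ has rank one. Modulo terms of degree at least $q-1$,
$$Q/\eta=E_{11}\eta-2E_{12}x+Jx^2\eta^{r-1}.$$
This has order $r+1$ at $P$, and its leading form contains the monomial $x^2\eta^{r-1}$.

By \eqref{key}, $Q/\eta$ is a unit at $P$ times $B+D$. Modulo terms of degree at least $q$, the form $B$ is linear in $x,\eta$ with coefficients which are $r$-th powers. Also $G=\ell^2$ modulo terms of degree at least $r$, where $\ell$ is a linear form in $x,\eta$. So $D\doteq\ell^{r+1}$ modulo terms of degree at least $2r-1$. Hence the part of $B+D$ of degree $r+1$ involves only $x^{r+1}$, $x^r\eta$, $x\eta^r$ and $\eta^{r+1}$. This is a contradiction.
\end{proof}

By Chevalley's theorem, a non-constant form over $\F_r$ of degree less than $k$ has a non-trivial zero in $U_0$. This has two consequences.

Firstly, the $\lambda_j$ have no common factor, since their greatest common divisor is defined over $\F_r$.

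Secondly, $\Pi$ is irreducible over $\F_r$. The number of its geometric components divides $k+1$, and so is coprime to $k$. Therefore {\em $\Pi$ is irreducible over $\F_q$}. In particular it is coprime to every $\lambda_j$.

Let $W_i\subset U^*$ be the span of the two coefficients of $\zeta_i(v)$, so that $\sigma W_i=W_{i+1}$. Let $(W_i)$ be the ideal it generates. For a set $I$ of indices put $W_I=\sum_{i\in I}W_i$. Row $i$ of $M(z(v))$ is an element of $W_i$ which vanishes at $v$. Any $k-1$ of the rows are independent for general $v$, so
\begin{equation} \label{dims}
\dim W_I\geqslant|I|+1\qquad(0<|I|<k).
\end{equation}

\begin{lemma} \label{rankone}
If $\Pi(v)=0$, then $c_0(z(v))$ has rank at most one.
\end{lemma}

\begin{proof}
We first show that an irreducible factor $g$ of $h_0$ which involves $Z_{k-1}$ divides $N_0$. Suppose that $g$ is coprime to an entry $N$ of $N_0$. Substitute $Z_i=Z^{r^{i-1}}$ for $1\leqslant i\leqslant k-2$, and $Z_{k-1}=X$.

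This turns $g$ and $N$ into forms of degree $O(r^{k-3})$ in $Z$ and $O(1)$ in $X$. They have no common factor involving $X$, because their resultant on a general line in the $X$-plane is the specialisation of a non-zero bounded multiform. By Lemma~\ref{graph}, their greatest common divisor after putting $X=Z^{r^{k-2}}$ has degree $O(r^{k-3})$.

On the other hand $\widehat N_0\doteq\widehat h_0E$, so after this substitution $g$ divides $N$. Its degree is then at least $r^{k-2}$. This is a contradiction, since $r$ is large.

Now suppose that the lemma is false. Since $\Pi$ is defined over $\F_r$ and irreducible over $\F_q$, every $c_i(z(v))$ then has rank two at a general point $v$ of any geometric component $\Pi_1$ of $\Pi$. Here we have used \eqref{pullback}.

For each $i$, some irreducible factor $g$ of $h_i$ vanishes on the image of $\Pi_1$ and does not divide $N_i$. By the first part and the symmetry $\sigma$, the factor $g$ involves neither $Z_{i-1}$ nor $Z_i$. It does not vanish on $V$, and $v\mapsto z(v)$ is a local isomorphism at a general point of $\Pi_1$. So the image of $\Pi_1$ is a component of $V\cap\{g=0\}$. Hence it contains the curve in $V$ through $z(v)$ along which only $z_{i-1}$ and $z_i$ vary.

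All the $l_i$ are non-zero at $z(v)$. So, as $i$ varies, the tangents to these curves span the tangent space of $V$. This is impossible, because the image of $\Pi_1$ is a hypersurface of $V$.
\end{proof}

\begin{lemma} \label{double}
For every $i$ we have $\Pi\in(W_i)^2$.
\end{lemma}

\begin{proof}
By symmetry we may take $i=0$. Row $0$ of $M(z(v))$ has its entries in $(W_0)$, so $\lambda_j\in(W_0)$ for $j\neq0$. By \eqref{pi}, $\Pi\in(W_0)$.

For general $v\in W_0^\perp$, let $K_v$ be the common kernel of the rows $j\neq0$ of $M(z(v))$. By \eqref{dims}, $z_j(v)\neq0$ for $j\neq0$.

Suppose that $K_v\not\subset W_0^\perp$. Then the union of the spaces $K_v$ has dimension at least $k-1$. For general $v'\in K_v$, the matrix $M(z(v'))$ kills both $v$ and $v'$, so $\lambda(v')=0$. This gives a common factor of the $\lambda_j$, a contradiction. Hence $K_v\subset W_0^\perp$, and the rows $j\neq0$ span a space containing $W_0$.

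If $\dim K_v\geqslant2$, this space has dimension at most $k-2$. Then $\lambda_0\in(W_0)$. Also, for $j\neq0$, the term of first order along $W_0^\perp$ in a minor omitting row $j$ is a minor of $k-1$ vectors from this space. So $\lambda_j\in(W_0)^2$. By \eqref{pi}, $\Pi\in(W_0)^2$.

If $\dim K_v=1$, then $\lambda_0\notin(W_0)$. Regard $\mu_0$ as a linear form in $z_0$. In the coordinates $(z_0,\eta_0)$, the matrix $c_0$ on $\bL_a$ is
$$\begin{pmatrix}l_0l_0^T&\frac12\mu_0\\ \frac12\mu_0^T&*\end{pmatrix}.$$
On $W_0^\perp$ we have $l_0=0$ by \eqref{li}, and the rank is at most one by Lemma~\ref{rankone}. So both coefficients of $\mu_0$ vanish there. Hence $\lambda_0\Pi\doteq\mu_0(z(v))$ lies in $(W_0)^2$, and so does $\Pi$.
\end{proof}

\begin{lemma} \label{basis}
There is a linear form $\theta$ over $\F_q$ which spans $W_I\cap W_{I'}$ for some $I$ and $I'$, and which has no non-trivial zero in $U_0$.
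\end{lemma}

\begin{proof}
Suppose first that $W_i\cap W_j\neq0$ for some $i\neq j$. By \eqref{dims} this intersection is spanned by one form $\theta$, which we may take over $\F_q$. If $\theta(v)=0$ for a non-zero $v\in U_0$, then rows $i$ and $j$ of $M(z(v))$ are both multiples of $\theta$. So $\lambda_l(v)=0$ for any third index $l$, contradicting Lemma~\ref{nozero}.

Suppose now that the $W_i$ meet pairwise in zero. We claim that, for $0<|I|<k$, any form in $\bigcap_{i\in I}(W_i)^2$ vanishes to order at least $|I|+1$ along $W_I^\perp$.

We use induction on $|I|$, the case $|I|=1$ being clear. Expanding in variables complementary to $W_I$, we reduce to the following statement: a non-zero form $P$ on $\bar U=U/W_I^\perp$ which lies in all these ideals has degree at least $|I|+1$.

Let $J=I$ if $\dim W_I\geqslant|I|+2$. Otherwise let $J=I\setminus\{i_0\}$, for any $i_0\in I$. Choose a general $v\in\bar U$, so that $P(v)\neq0$. The rows $j\in J$ of $M(z(v))$ have a common kernel of dimension at least two in $\bar U$. So there is a projective line through $v$ which meets each $W_j^\perp$, $j\in J$, in a point.

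Partition $J$ into $b$ classes according to this point. Each class $J'$ has $W_{J'}\neq W_I$, so it is a proper subset of $I$. By induction $P$ vanishes to order at least $|J'|+1$ at the corresponding point. Therefore $\deg P\geqslant|J|+b$.

This proves the claim, unless $\dim W_I=|I|+1$ and $b=1$ for every choice of $i_0$. In that case the spaces $W_{I\setminus\{i\}}$, $i\in I$, are hyperplanes of $W_I$, by \eqref{dims}. They are independent, because $W_i$ lies in all of them but one. So they meet in a space of dimension one. This space contains the non-zero space $W_i\cap W_{I\setminus\{i\}}$ for every $i\in I$. So the $W_i$, $i\in I$, have a common non-zero vector, contrary to our assumption. The claim is proved.

Since $k\geqslant3$, the form $\lambda_0$ is not constant. Let $v$ be a general point of one of its components. Then $\Pi(v)\neq0$, and the rows $j\neq0$ of $M(z(v))$ are dependent. So there is a line through $v$ which meets every $W_j^\perp$ with $j\neq0$. Partition these indices into $b$ classes as before. By the claim and Lemma~\ref{double},
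$$k+1=\deg\Pi\geqslant k-1+b.$$

By \eqref{dims}, $b\neq1$. So there are two classes $I$ and $I'$, and $v\in W_I^\perp+W_{I'}^\perp$. By \eqref{dims} this subspace has dimension at most $k-1$, and there are only finitely many such subspaces. So one of them is a hyperplane and is equal to our component. Its equation $\theta$ spans $W_I\cap W_{I'}$ and divides $\lambda_0$. By Lemma~\ref{nozero}, $\theta$ has no non-trivial zero in $U_0$.
\end{proof}

\begin{lemma} \label{kthree}
The case $k\geqslant3$ does not occur.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the Cartier operator on $\K[v_1,\ldots,v_k]$. It is additive, it sends
$$\alpha\,(v_1\cdots v_k)^{r-1}\prod v_i^{rb_i}\quad\text{to}\quad\alpha^{1/r}\prod v_i^{b_i},$$
and it kills all other monomials. Since it comes from an intrinsic operator on differential forms of top degree, a linear change of coordinates multiplies it by a non-zero constant.

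As $\deg\Pi=k+1$, the map $\phi\mapsto\mathcal C(\Pi^{r-1}\phi)$ sends $U^*$ to itself. We claim that it preserves each $W_i$. Take coordinates in which $W_i=\langle v_1,v_2\rangle$. For $\phi\in W_i$, Lemma~\ref{double} gives $\Pi^{r-1}\phi\in(v_1,v_2)^{2r-1}$. So every monomial which survives has $b_1+b_2\geqslant1$, as claimed.

The map is additive and semilinear, so it also preserves sums and intersections of the $W_i$. In particular it preserves each of the lines $\langle\sigma^j\theta\rangle$, where $\theta$ is given by Lemma~\ref{basis}.

The form $\theta$ is an $\F_r$-linear bijection from $U_0$ to $\F_q$, so $\theta,\sigma\theta,\ldots,\sigma^{k-1}\theta$ is a basis of $U^*$. The linear map
$$\Phi(\phi)=\sigma\,\mathcal C(\Pi^{r-1}\phi)$$
sends each vector of this basis to a multiple of the next, cyclically. Hence $\Phi$ has trace zero.

In coordinates defined over $\F_r$, the trace of $\Phi$ is the sum, over $i$, of the coefficient of $(v_1\cdots v_k)^{r-1}v_i^{r-1}$ in $\Pi^{r-1}$. These are the only monomials of degree $(k+1)(r-1)$ which have a non-zero sum over $\F_r^k$. Therefore
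$$\sum_{v\in U_0}\Pi(v)^{r-1}=(-1)^k\operatorname{tr}\Phi=0.$$
But by Lemma~\ref{nozero} this sum is $q-1$, which is not zero in $\F_r$.
\end{proof}

\section{Proof of Theorem~\ref{main}.}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\varepsilon_0>0$ be an absolute constant such that the arguments of Sections~\ref{sec:tangent} to~\ref{sec:form} apply whenever $t\leqslant\varepsilon_0q$. Put $\varepsilon=\varepsilon_0/4$, and let $A$ be an arc of size $q+2-t>(1-\varepsilon)q$.

If $q\leqslant1/\varepsilon$, then $|A|\geqslant q$. In this case $A$ is contained in a conic, by Segre's classification of the arcs of size $q$ and $q+1$ \cite{Segre1955a,Segre1955b}, see also \cite[Section 4]{BL2018}.

If $q>1/\varepsilon$, then $t<\varepsilon q+2<\varepsilon_0q$. If $t_0=1$, we saw in Section~\ref{sec:tangent} that $A$ is contained in a conic. If $t_0\geqslant2$, then Theorem~\ref{tensor} gives $q=r^k$ with $k\geqslant2$. By Lemma~\ref{kthree} we have $k=2$, and by Lemma~\ref{ktwo} the arc is contained in a Kestenband arc.
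\end{proof}

\end{document}
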